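\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Herm}{Herm}
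\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The archimedean arithmetic fundamental lemma]{Derivatives of Gaussian orbital integrals and the archimedean arithmetic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mihatsch, Sankaran and Yang used the Kudla--Millson form to define a Gaussian test function for the Jacquet--Rallis trace formula. We prove in every rank that its orbital integrals vanish to order at least $k$ in signature $(n-k,k)$, and that their first derivative in signature $(n-1,1)$ is given exactly by the integral of a Green form over the complex ball. We deduce the archimedean identity in the semi-global conjecture of Rapoport--Smithling--Zhang, with the correction term taken on the unitary group. The main tool is a heat operator which passes from rank $n-1$ to rank $n$ on both sides.
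\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wei Zhang's approach \cite{Z12} to the arithmetic Gan--Gross--Prasad conjecture compares the derivative of the trace formula of Jacquet--Rallis \cite{JR} with heights of diagonal cycles, one place at a time. At the inert places of good reduction, the identity one needs is the arithmetic fundamental lemma of \cite{Z21,MZ}.

At the archimedean places, the expected identity is \cite[Conjecture 8.13 (ii)]{RSZ}. The papers \cite{Z21,MZ} work instead with partial Gaussian test functions, which see one characteristic polynomial at a time. A natural test function for all orbits was found by Mihatsch, Sankaran and Yang \cite{MSY}. We show here that it satisfies an exact analogue of the arithmetic fundamental lemma.

\subsection{Gaussian test functions}
Let $G=\GL_n(\R)$ act by conjugation on $\gl_{n+1}(\R)$. For a hermitian space $V$ of dimension $n$, put $V^\sharp=V\oplus\C e$ with $(e,e)=1$, and let $U(V)$ act on the space $\Herm(V^\sharp)$ of self-adjoint operators. These are the Lie algebras of \cite{MSY} divided by $i$. Both carry the quadratic form $Q(y)=\tr(y^2)$.

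A regular semi-simple $y\in\gl_{n+1}(\R)$ matches an orbit in $\Herm(V^\sharp)$ for exactly one signature $(n-k,k)$ of $V$. We call $k$ the \emph{index} of $y$. For a Schwartz function $\phi$ and $s\in\C$, put
\begin{equation}\label{eq:orb}
\Orb(y,\phi,s)=\eps(y)e^{s\ell(y)}\int_G\phi(g^{-1}yg)\,\eta(g)|\det g|^s\,dg .
\end{equation}
Here $\eta=\sgn\circ\det$, and the factors $\eps(y)=\pm1$ and $\ell(y)\in\R$ of \S\ref{ss:matching} make the expression depend only on the orbit. We write $\partial\Orb(y,\phi)$ for the derivative at $s=0$.

Let $\Phi$ be the function of \cite[Theorem 1.2]{MSY}, obtained by pulling back the Kudla--Millson form. It is a \emph{Gaussian test function}: $\Orb(y,\Phi,0)$ equals $e^{-2\pi Q(y)}$ in index $0$ and vanishes in positive index.

\subsection{Main result}
Let $V$ have signature $(n-1,1)$. Let $D$ be the ball of negative lines in $V$, with tautological line bundle $L$. Each $x\in\Herm(V^\sharp)$ defines a holomorphic section
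\begin{equation}\label{eq:section}
\sigma_x\colon\ l\longmapsto xl\bmod L
\end{equation}
of the rank $n$ bundle $\Hom(L,V^\sharp/L)$, which we endow with four times its natural hermitian form. Let $\fg(\sigma_x)$ be the Green form of Bismut--Gillet--Soul\'e, recalled in \S\ref{ss:forms}. It has type $(n-1,n-1)$, which is the top degree on $D$. For regular semi-simple $x$, the section has no zeros, and the archimedean intersection number is
\[
\Int(x)=\frac12\int_D\fg(\sigma_x).
\]

\begin{thm}[see \S\ref{ss:proof}]\label{thm:main}
Let $n\ge1$, and let $y\in\gl_{n+1}(\R)$ be regular semi-simple of index $k$.

\smallskip\noindent
(1) The function $\Orb(y,\Phi,s)$ vanishes at $s=0$ to order at least $k$. For each $0\le k\le n$, the order equals $k$ on a non-empty open set of elements of index $k$.

\smallskip\noindent
(2) We have
\[
\partial\Orb(y,\Phi)=\begin{cases}
e^{-2\pi Q(y)}\Int(x)&\text{if $k=1$ and $y$ matches $x$,}\\
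0&\text{if $k\neq1$.}
\end{cases}
\]
\end{thm}

There is no correction term in (2). Part (1) has no counterpart over a $p$-adic field, where there are only two hermitian spaces. It is needed globally as soon as $n\ge3$, because orbits of every odd index enter the derivative of the trace formula.

\subsection{Extension to Lie groups}
Let $S_{n+1}=\{\gamma\in\GL_{n+1}(\C)\mid\gamma\overline\gamma=1\}$. Matching with $U(V^\sharp)$, the index, and orbital integrals are defined as before. Let $D^\sharp$ be the ball for $V^\sharp$, and let $\Delta\subset D\times D^\sharp$ be the diagonal copy of $D$. Given a rapidly decreasing invariant Green current $\cG$ for $\Delta$, the star product defines a local height $\Int_\cG(g)$ of $\Delta$ against its translate by $g\in U(V^\sharp)$; see Definition \ref{def:green}.

\begin{thm}[see \S\ref{s:group}]\label{thm:group}
There is a Schwartz function $\phi$ on $S_{n+1}$ with the following properties, where $\gamma$ denotes a regular semi-simple element of index $k$.

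\smallskip\noindent
(1) $\Orb(\gamma,\phi,s)$ is $1+O(s^2)$ if $k=0$, and is $O(s^k)$ in general.

\smallskip\noindent
(2) For every Schwartz Green current $\cG$ there is a Schwartz function $f_\cG$ on $U(V^\sharp)$ such that
\[
\partial\Orb(\gamma,\phi)=\Int_\cG(g)+\Orb(g,f_\cG)
\]
whenever $k=1$ and $\gamma$ matches $g$.
\end{thm}

\subsection{Heights of diagonal cycles}
Consider a compact Shimura variety of neat level $K$ for $U(n-1,1)\times U(n,1)$, uniformized at a real place $v_0$. Let $\langle\ ,\ \rangle_{v_0}$ be the archimedean height pairing defined by admissible Green currents. The remaining notation is explained in \S\ref{s:global}.

\begin{thm}[see Theorem \ref{thm:global}]\label{thm:intro_global}
There is a Schwartz function $f_K$ on $U(n,1)$ with the following property. Let $Z_1,Z_2$ be linear combinations of Hecke translates of the diagonal cycle which satisfy the regular support condition. Let $f$ be the associated test function and $f'$ a transfer of $f$. Then
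\[
\partial J_{v_0}(f')=\operatorname{vol}(K)\,\langle Z_1,Z_2\rangle_{v_0}+J(f_K\otimes f),
\]
where $\partial J_{v_0}$ is the contribution of $v_0$ to the derivative of the linear trace formula, and $J$ is the unitary trace formula.
\end{thm}

Up to normalization, this is the identity of \cite[Conjecture 8.13 (ii)]{RSZ} at an archimedean place, with two differences. We prove it for the Schwartz function $\phi$ of Theorem \ref{thm:group}, not for every Gaussian test function. Moreover, our correction term lives on the unitary group. Moving it to the linear side is a question of smooth transfer, which we do not address; see Remark \ref{rmk:transfer}.

\subsection{Earlier work}
The case $n=1$ of Theorem \ref{thm:main} is computed in \cite[\S12]{Z21}. The closest work is that of Qiu \cite{Qiu}. For $n=2$, he compares the two sides of Theorem \ref{thm:main} (2) by explicit calculation and deduces a version of Theorem \ref{thm:group} (2). He also shows, in every rank, that periods of diagonal Green currents agree with their Lie algebra counterparts up to orbital integrals. Our \S\ref{ss:comparison} is a variant of that argument.

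Qiu reports in \cite[\S1.4]{Qiu} that Yu Luo has announced an archimedean comparison in arbitrary rank, and he points to a machine-generated proposal for a proof which he has not verified. We have seen neither, and they may overlap with our results in index $1$. We know of no earlier statement of Theorem \ref{thm:main} (1). Nor do we know of one of Proposition \ref{prop:admissible}, which removes the second correction term discussed in \cite[\S1.3]{Qiu}.

\subsection{Strategy of proof}
Write $y$ in terms of an $n\times n$ matrix $A$, a vector variable $b$, and a scalar. After removing an elementary term, each side of Theorem \ref{thm:main} (2) becomes the integral of a form that depends only on $A$ against the Kudla--Millson form of $b$. If the Kudla--Millson form is replaced by the cycle to which it is dual, one obtains the same quantity in rank $n-1$.

This replacement loses no information. As a distribution in $b$, the Kudla--Millson form is obtained from the cycle by a heat operator $\cK$ which does not depend on the point of the symmetric space. The operator is an average of elements of the Weil representation, so it respects transfer, and (2) follows by induction. For $s\ne0$ it can change the signature, but each change of sign costs a factor $s$. This gives (1).

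Combining an induction on the rank with the Weil representation is the idea behind \cite{Z21} and behind Beuzart-Plessis's proof \cite{BP} of the fundamental lemma. The heat operator comes from the theory of indefinite theta series, where it turns sign functions into error functions \cite{Vigneras,Zwegers,ABMP}.

\section{Setting}

\subsection{Orbits and matching}\label{ss:matching}
Let $e$ also denote the last standard basis vector of $\C^{n+1}$. For a complex matrix $y$ of size $n+1$, put
\[
\Delta^+(y)=\det(e,ye,\dots,y^ne),\qquad \Delta^-(y)=\Delta^+({}^ty).
\]
It is regular semi-simple if both are non-zero. Two such matrices match if they are conjugate under $\GL_n(\C)$, a basis of $V$ being chosen. We set
\[
\ell(y)=\tfrac12\log|\Delta^-(y)/\Delta^+(y)|,\qquad\text{and}\qquad \eps(y)=\sgn\Delta^-(y)\ \text{ for real }y.
\]
Then $\ell(g^{-1}yg)=\ell(y)+\log|\det g|$, and $\eps$ is the transfer factor of \cite[\S5.1]{MSY}. On the unitary side, $\Orb(x,f)=\int_{U(V)}f(h^{-1}xh)\,dh$. We write conjugation as $g\cdot y$ and use the block forms
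\[
y=\begin{pmatrix}A&v\\w&d\end{pmatrix},\qquad x=\begin{pmatrix}A&u\\u^*&d\end{pmatrix}.
\]
Thus $\Delta^+(y)=(-1)^n\det(v,Av,\dots,A^{n-1}v)$. Matching means that $d$ and the characteristic polynomial of $A$ agree, and that $wA^jv=(A^ju,u)$ for all $j$. The index is locally constant.

To treat both sides at once, we write an element as $(A,b,d)$. Here $b=(v,w)$ or $b=u$, and $W$ denotes the space of all $b$. We put $q=wv$, respectively $q=(u,u)$, so that $Q(b)=2q$.

Let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$, for a Euclidean norm invariant under the standard maximal compact subgroup. Passing from $y$ to $g^{-1}\cdot y$ multiplies the invertible matrix $(v,\dots,A^{n-1}v)$ by $g^{-1}$, and the matrix with rows $wA^j$ by $g$. Hence, on either side and locally uniformly in the regular semi-simple element $y$,
\begin{equation}\label{eq:proper}
\|g\|\le C(1+|g^{-1}\cdot y|)^n .
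\end{equation}

\subsection{Descent along a vector}\label{ss:flat}
Let $y$ be regular semi-simple with $q>0$. After conjugation, $v={}^tw$ is $\sqrt q$ times the last basis vector of $\R^n$. Then $y^\flat:=A\in\gl_n(\R)$ is an element of the setting of rank $n-1$, well defined up to $\GL_{n-1}(\R)$. For this representative,
\[
\Delta^\pm(y)=(-1)^nq^{n/2}\Delta^\pm(y^\flat).
\]
So $y^\flat$ is regular semi-simple, $\ell(y)=\ell(y^\flat)$ and $\eps(y)=(-1)^n\eps(y^\flat)$.

Similarly, let $x^\flat$ be the operator $A$ on $V=u^\perp\oplus\C q^{-1/2}u$. If $y$ matches $x$, then $y^\flat$ matches $x^\flat$. In particular, $y$ and $y^\flat$ have the same index.

\subsection{Descent along a matrix}\label{ss:torus}
Call $A$ \emph{separable} if its characteristic polynomial is. In this case $B=\R[A]$ is a product of copies of $\R$ and $\C$. On the linear side we can identify $W$ with $B\times B$ so that $q=\tr_{B/\R}(vw)$ and the centralizer $B^\times$ acts by $(tv,t^{-1}w)$. Up to non-zero constants, $\Delta^+=\Nm(v)$ and $\Delta^-=\Nm(w)$. For fixed $A$ and $d$, the regular semi-simple orbits are thus parametrized by
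\[
m=vw\in B^\times .
\]
Let $c\in B^\times$ have real coordinates $\pm1$ and complex coordinates $1$. Let $B_c$ be the connected component of $B^\times$ containing $c$. Put $V_c=B\otimes_\R\C$, with hermitian form $\tr(cu\overline{u'})$. The orbit with parameter $m\in B_c$ matches $(A,u,d)$, where $u\in V_c$ satisfies $cu\overline u=m$. Therefore its index is
\begin{equation}\label{eq:index}
k(m)=\#\{\text{complex factors of }B\}+\#\{\text{negative real coordinates of }m\}.
\end{equation}

\section{Thom forms and Green forms}

\subsection{Transgression}\label{ss:forms}
Let $\sigma$ be a section of an oriented Euclidean vector bundle of rank $\rho$ with a metric connection. We use the Mathai--Quillen form $\psi(\sigma)$ and the transgression form $\zeta(\sigma)$ from \cite{MQ} and \cite[\S4.1]{MSY}, the latter multiplied by $2\sqrt\pi$. They have degrees $\rho$ and $\rho-1$. Each is $e^{-2\pi|\sigma|^2}$ times a universal polynomial in $\nabla\sigma$ and the curvature, with one further factor linear in $\sigma$ in the case of $\zeta$. The form $\psi$ is closed and multiplicative in direct sums.

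Suppose that $\sigma$ is transversal to the zero section. Then $\delta(\sigma)=\lim_{t\to\infty}\psi(t\sigma)$ is the current of integration over the zero locus, co-oriented by $\sigma$. By \cite[Propositions 4.3--4.5]{MSY},
\begin{equation}\label{eq:real_green}
\fh(\sigma):=\int_1^\infty\zeta(t\sigma)\frac{dt}t\quad\text{is locally integrable, and}\quad d\fh(\sigma)=\psi(\sigma)-\delta(\sigma).
\end{equation}

Now let $\sigma$ be a holomorphic section of a hermitian bundle of complex rank $r$, so that $\rho=2r$. Put $dd^c=\frac i{2\pi}\partial\dbar$. We use the following results of \cite[\S3]{BGS}, in the form of \cite[\S2]{GS}. There are forms $\omega(\sigma)$ and $\nu(\sigma)$ of types $(r,r)$ and $(r-1,r-1)$. Each is $e^{-2\pi|\sigma|^2}$ times a universal polynomial in $\nabla\sigma$, its conjugate, and the curvature. They satisfy
\begin{equation}\label{eq:bgs}
t\partial_t\,\omega(t\sigma)=-dd^c\nu(t\sigma),\qquad
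\nu(\sigma_1\oplus\sigma_2)=\nu(\sigma_1)\omega(\sigma_2)+\omega(\sigma_1)\nu(\sigma_2).
\end{equation}
For $r=1$ we have $\omega(\sigma)=\psi(\sigma)$ and $\nu(\sigma)=2e^{-2\pi|\sigma|^2}$. (Our $\nu$ is twice the relevant component of the form $\nu^o$ in \cite{GS}.) The Green form is
\[
\fg(\sigma)=\int_1^\infty\nu(t\sigma)\frac{dt}t .
\]
For transversal $\sigma$ it is locally integrable, and $dd^c\fg(\sigma)=\omega(\sigma)-\delta(\sigma)$. All these constructions commute with pullback.

\subsection{Symmetric spaces}
Let $(\mathsf G,Y)$ be either $G$ with $X=G/O(n)$, or $U(V)$ with $D$, where $V$ has signature $(n-1,1)$. Let $o\in Y$ be the base point. The function $\|\cdot\|$ descends to $Y$.

The Cartan involution at $z\in Y$ splits $\gl_{n+1}(\R)$, respectively $\Herm(V^\sharp)$, into a positive and a negative subspace. The negative subspaces form a homogeneous bundle $E$ with metric $-2Q$ and an invariant connection. Orthogonal projection of $y$ gives a section $\sigma_y$. In the unitary case $E=\Hom(L,V^\sharp/L)$, and the section is \eqref{eq:section}. The block decomposition splits $E$, together with its connection, and gives
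\[
\sigma_y=\sigma_A\oplus\sigma_b .
\]
In the linear case we orient the two summands so that $\psi(\sigma_y)=\psi(\sigma_A)\wedge\psi(\sigma_b)$.

Let $|\cdot|^2$ be the Siegel majorant at $o$. Then
\begin{equation}\label{eq:majorant}
|g^{-1}\cdot y|^2=Q(y)+|\sigma_y(go)|^2,
\end{equation}
and likewise for $A$ and $b$. Let $\sigma$ be one of the three sections, and let $\rho$ be the real rank of its bundle. By \eqref{eq:majorant}, all covariant derivatives of $\sigma$ are $O(1+|\sigma|)$. So for $t\ge1$,
\begin{equation}\label{eq:bounds}
|\psi(t\sigma)|,\ |\omega(t\sigma)|\le Ct^\rho e^{-\pi t^2|\sigma|^2},\qquad
|\zeta(t\sigma)|,\ |\nu(t\sigma)|\le Ct^{\rho-1}e^{-\pi t^2|\sigma|^2}.
\end{equation}
The covariant derivatives obey the same bounds with larger powers of $t$.

If $x$ is regular semi-simple, then $\sigma_x$ has no zero, since an eigenvector of $x$ in $V$ would be orthogonal to every $x^je$. By \eqref{eq:proper} and \eqref{eq:majorant}, it follows that $|\sigma_x(z)|\ge C^{-1}\|z\|^{1/n}$, locally uniformly in $x$. Thus $\Int(x)$ converges and is continuous in $x$.

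For $n\ge2$, let $\rho$ be the rank of the bundle of $\sigma_A$, and put
\[
\mu_A=\int_1^\infty t^{\rho-2}e^{-t^2|\sigma_A|^2}\,dt .
\]
By \eqref{eq:bounds}, we have for $t\ge 1$
\begin{equation}\label{eq:mu}
|\psi(\sigma_A)|\le C\mu_A,\qquad |\fh(t\sigma_A)|,\ |\fg(t\sigma_A)|\le Ce^{-t^2|\sigma_A|^2}\mu_A .
\end{equation}

\begin{lem}\label{lem:integrable}
Let $n\ge2$ and let $A$ be separable. Then $\sigma_A$ is transversal, and
\[
\int_Y\mu_A(z)\|z\|^{-a}\,dz<\infty\qquad\text{for all }a>0.
\]
If $(A,b,d)$ is regular semi-simple, then $\mu_Ae^{-|\sigma_b|^2}\|z\|^N$ is integrable on $Y$ for all $N$.
\end{lem}

\begin{proof}
Move a zero of $\sigma_A$ to $o$. Up to sign, the derivative of $\sigma_A$ there is the commutator with $A$. It is surjective because $A$ is diagonal in an orthogonal basis, with distinct entries. By transversality, the integral of $e^{-t^2|\sigma_A|^2}$ over a compact set is $O(t^{-\rho})$. So $\mu_A$ is locally integrable.

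The centralizer $T$ of $A$ is a torus, and the orbit $T\backslash\mathsf G$ of $A$ is closed. Represent each coset by an element $g$ of minimal norm. This norm is a locally bounded semi-algebraic function on a closed semi-algebraic set, so it is bounded by a polynomial in $|g^{-1}\cdot A|$. The volume of the orbit also grows polynomially. Now $\mu_A$ is $T$-invariant, and it is $O(e^{-|\sigma_A|^2})$ where $|\sigma_A|\ge1$. Hence \eqref{eq:majorant} gives
\[
\int_{T\backslash\mathsf G}\mu_A(go)\|g\|^N\,dg<\infty\qquad\text{for all }N.
\]
It remains to bound the integrals over $T$ by a power of $\|g\|$. For the first claim, use $\|tg\|^{-a}\le\|g\|^a\|t\|^{-a}$ and note that $\|t\|^{-a}$ is integrable on a torus. For the second, \eqref{eq:proper} gives
\[
\|t\|\le C(1+|t^{-1}b|)^n\le C\|g\|^n(1+|(tg)^{-1}b|)^n .
\]
So $e^{-|\sigma_b(tgo)|^2}$ is $O\big((\|g\|^n/\|t\|)^M\big)$ for every $M$.
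\end{proof}

Each integration by parts below is justified by these estimates, using compactly supported cutoff functions which increase to $1$ and whose first two derivatives tend to $0$ uniformly.

\subsection{Orbital integrals as integrals of forms}
Put
\[
I(y,s)=e^{2\pi Q(y)}\Orb(y,\Phi,s),
\]
and let a prime denote the derivative at $s=0$. Let $\lambda(go)=\log|\det g|$, a function on $X$, and put $\ell_y=\ell(y)+\lambda$. We orient $X$ as in \cite[Proposition 3.2]{MSY}. The computation in the proof of \cite[Theorem 4.15]{MSY}, with $|\det g|^s$ inserted, gives
\begin{equation}\label{eq:I}
I(y,s)=\eps(y)\int_Xe^{s\ell_y}\psi(\sigma_y).
\end{equation}
By \cite[Propositions 3.1 and 3.2]{MSY}, the section $\sigma_y$ has no zero in positive index. In index $0$ it has a single zero $go$, which is transversal of sign $\eps(y)$. There $g^{-1}\cdot y$ is symmetric, so $\ell_y(go)=\ell(g^{-1}\cdot y)=0$. Thus \eqref{eq:real_green} gives, in every index,
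\begin{equation}\label{eq:Iprime}
I'(y)=-\eps(y)\int_Xd\lambda\wedge\fh(\sigma_y).
\end{equation}
Neither $I$ nor $\Int$ depends on $d$. For $n=1$ we write $I(y,s)=I_1(m,s)$, where $m=vw$.

\begin{lem}[{cf. \cite[\S12]{Z21}}]\label{lem:rank1}
If $m>0$, then $I_1(m,s)=1+O(s^2)$. If $m<0$, then
\[
I_1(m,s)=s\int_1^\infty e^{-8\pi t^2|m|}\frac{dt}t+O(s^2).
\]
In particular, Theorem \ref{thm:main} holds for $n=1$.
\end{lem}

\begin{proof}
We may take $w=|v|$. Put $a=2|m|^{1/2}$. Then \eqref{eq:I} reads
\[
I_1(m,s)=\sqrt2\int_{\tau\in\R}e^{s\tau}e^{-2\pi r(\tau)^2}\,dr(\tau),
\]
where $r=a\sinh\tau$ if $m>0$ and $r=a\cosh\tau$ if $m<0$. In the first case this is even in $s$, with value $1$ at $0$. In the second it is odd, and integration by parts gives
\[
I_1'(m)=\sqrt2\int_1^\infty\!\!\int_\R a\cosh\tau\;e^{-2\pi t^2a^2\cosh^2\tau}\,d\tau\,dt=\int_1^\infty e^{-2\pi t^2a^2}\frac{dt}t .
\]
On the unitary side, $D$ is a point and $|\sigma_x|^2=4|m|=a^2$. So the last integral is $\frac12\fg(\sigma_x)$.
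\end{proof}

\subsection{Separating the two variables}
Assume that $n\ge2$ and that $A$ is separable. In the notation of \S\ref{ss:torus}, put $P(m,s)=\prod_iI_1(m_i,s)$ if $B=\R^n$, and $P(m,s)=0$ otherwise. Define
\[
\beta_A=-d\lambda\wedge\fh(\sigma_A)\ \text{ on }X,\qquad\qquad \beta_A=\tfrac12\fg(\sigma_A)\ \text{ on }D.
\]

\begin{prop}\label{prop:split}
For regular semi-simple $y$ and $x$ with parameter $m$,
\begin{align}
I(y,s)&=P(m,s)+s\,\eps(y)\int_Xe^{s\ell_y}\beta_A\wedge\psi(\sigma_b),\label{eq:splitGL}\\
\Int(x)&=P'(m)+\int_D\beta_A\wedge\psi(\sigma_u).\label{eq:splitU}
\end{align}
\end{prop}

\begin{proof}
Insert $\psi(\sigma_A)=\delta(\sigma_A)+d\fh(\sigma_A)$ in \eqref{eq:I} and integrate by parts. This gives \eqref{eq:splitGL}, with $P$ replaced by
\[
\eps(y)\int_Xe^{s\ell_y}\delta(\sigma_A)\wedge\psi(\sigma_b).
\]
The section $\sigma_A$ has zeros only if $B=\R^n$. In that case we may take $A$ diagonal, and the zero locus is the flat of diagonal inner products. Over it, the bundle of $\sigma_b$ is a sum of $n$ lines. Moreover, $\ell(y)=\frac12\sum\log|w_i/v_i|$ and $\eps(y)=\pm\prod\sgn w_i$. So the integral is $\pm P(m,s)$, with a sign independent of $b$. Taking $s=0$ and all $m_i>0$ shows that the sign is $+$.

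Identity \eqref{eq:splitU} is a star product formula of the kind proved in \cite[\S2]{GS}. For $t\ge1$, put $R(t)=\int_D\fg(t\sigma_A)\wedge\omega(t\sigma_u)$. By \eqref{eq:bgs} and the Green equation,
\begin{align*}
t\partial_tR(t)&=-\int_D\nu(t\sigma_A)\omega(t\sigma_u)-\int_D\big(\omega(t\sigma_A)-\delta(\sigma_A)\big)\nu(t\sigma_u)\\
&=-\int_D\nu(t\sigma_x)+\int_D\delta(\sigma_A)\nu(t\sigma_u).
\end{align*}
The integrand of $R(t)$ is at most $Ct^2e^{-t^2|\sigma_x|^2}\mu_Ae^{-|\sigma_u|^2}$. So $R(t)\to0$ as $t\to\infty$. Integrating against $dt/t$ gives
\[
2\Int(x)=R(1)+\int_D\delta(\sigma_A)\fg(\sigma_u).
\]
The zeros of $\sigma_A$ are the negative eigenlines of $A$. If $B$ has a complex factor, that factor is a hyperbolic plane in $V$ with isotropic eigenlines, and there is no zero. Otherwise there is exactly one, corresponding to the negative coordinate $m_i$, and $|\sigma_u|^2=4|m_i|$ there. In both cases the last integral is $2P'(m)$ by Lemma \ref{lem:rank1}.
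\end{proof}

For $b\ne0$, the section $\sigma_b$ has zeros only if $q>0$. It is then transversal, because the level set of $Q$ through $b$ is a single orbit.

\begin{prop}\label{prop:period}
For regular semi-simple $y$ and $x$ with $q>0$,
\begin{gather*}
\eps(y)\int_Xe^{s\ell_y}\psi(\sigma_A)\wedge\delta(\sigma_b)=I(y^\flat,s),\\
\eps(y)\int_X\beta_A\wedge\delta(\sigma_b)=I'(y^\flat),\qquad
\int_D\beta_A\wedge\delta(\sigma_u)=\Int(x^\flat).
\end{gather*}
\end{prop}

\begin{proof}
The zero locus of $\sigma_u$ is the ball of $u^\perp$, and $\sigma_A$ restricts on it to $\sigma_{x^\flat}$. This proves the last identity.

The other two left hand sides depend only on the orbit of $y$, because $\delta(\sigma_b)$ transforms under $G$ in the same way as $\psi(\sigma_b)$. Take the representative of \S\ref{ss:flat}. The zero locus of $\sigma_b$ is then the symmetric space of $\GL_{n-1}(\R)$. On it, $\sigma_A$ and $\ell_y$ restrict to $\sigma_{y^\flat}$ and $\ell_{y^\flat}$. By \eqref{eq:I} and \eqref{eq:Iprime} in rank $n-1$, both identities hold up to a common sign which does not depend on $y$.

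To find the sign, take $y$ of index $0$ and $s=0$. Stokes' formula on the zero locus of $\sigma_b$ gives
\[
\int_X\psi(\sigma_A)\wedge\delta(\sigma_b)=\int_X\delta(\sigma_A)\wedge\delta(\sigma_b)=\int_X\delta(\sigma_y)=\eps(y).
\]
Since $I(y^\flat,0)=1$, the sign is $+$.
\end{proof}

\section{Induction on the rank}

\subsection{The heat operator}
Let $\cF$ be the Fourier transform on $W$ for the character $e^{2\pi it}$, the pairing $Q(b+b')-Q(b)-Q(b')$, and the self-dual measure. Fix a Schwartz function $\kappa$ on $\R$ with $\kappa(t)=e^{\pi t}$ for $t\le1$. Write $\kappa(t)=\int\widehat\kappa(\tau)e^{2\pi i\tau t}d\tau$. On $\cS(W)$, define
\begin{equation}\label{eq:K}
\cK=\cF^{-1}\kappa(Q)\cF=\int_\R\widehat\kappa(\tau)\,\cU_\tau\,d\tau,\qquad \cU_\tau=\cF^{-1}e^{2\pi i\tau Q}\cF .
\end{equation}
The integral converges in $\cS(W)$, since each seminorm of $\cU_\tau f$ grows polynomially in $\tau$. The operator $\cK$ commutes with $O(W)$. It is its own transpose, so it extends to tempered distributions.

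For $z\in Y$, let $\psi_z$ be the function $b\mapsto\psi(\sigma_b)(z)$ on $W$. It takes values in an exterior power of $T_z^*Y$.

\begin{lem}\label{lem:heat}
As $t\to\infty$, the functions $\psi_z(tb)$ converge to a tempered measure $\delta_z$ on $W$, and
\[
\psi_z=\cK\delta_z .
\]
For $f\in\cS(W)$, the integrals of $|f|$ against $|\psi_z|$ and against $|\delta_z|$ are $O(\|z\|^{-1})$.
\end{lem}

\begin{proof}
By equivariance, the first claim reduces to $z=o$. Choose coordinates $b=(b_+,b_-)$ adapted to $o$ with $Q=\frac12(b_+^2-b_-^2)$. Let $\rho$ be the number of negative coordinates. By Branchereau's theorem \cite{Br}, see \cite[Definition 4.6 and Theorem 4.7]{MSY}, the function $\psi_o$ is $2^{\rho/2}e^{2\pi Q}$ times the pullback of the Kudla--Millson form \cite{KM} of $W$. Conjugating the Howe operator by the Gaussian, we obtain
\[
\psi_o(b)=2^{\rho/2}e^{-2\pi b_-^2}\prod_{j=1}^\rho\Big(\sum_i\Big(b_{+,i}-\frac1{4\pi}\frac\partial{\partial b_{+,i}}\Big)\varpi_{ij}\Big)\cdot1
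\]
for certain $\varpi_{ij}\in T_o^*Y$. Let $p(b_+)=\prod_j\sum_ib_{+,i}\varpi_{ij}$, which is homogeneous of degree $\rho$. Let $\Delta_+$ be the Laplacian in $b_+$. Conjugation by $e^{-\Delta_+/8\pi}$ takes $b_{+,i}$ to $b_{+,i}-\frac1{4\pi}\partial/\partial b_{+,i}$. Therefore
\[
\psi_o=\big(e^{-\Delta_+/8\pi}p\big)(b_+)\cdot2^{\rho/2}e^{-2\pi b_-^2},\qquad \delta_o=p(b_+)\,\delta_0(b_-),
\]
where $\delta_0$ is the Dirac measure. Taking Fourier transforms gives
\[
\cF\psi_o=e^{\pi b_+^2/2}e^{-\pi b_-^2/2}\,\cF\delta_o=e^{\pi Q}\,\cF\delta_o .
\]
The distribution $\cF\delta_o$ is supported on $b_+=0$, and $e^{\pi Q}=\kappa(Q)$ in a neighborhood of this subspace. This proves the first claim.

For the estimate, write $z=go$ and substitute $gb$ for $b$. We must integrate $|f(gb)|$ against $|\psi_o|$ and $|\delta_o|$. Since $b_+^2=b_-^2+2Q(gb)$, any power of $|b_+|$ is bounded by powers of $1+|b_-|$ and $1+|gb|$. So both integrands are at most
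\[
C(1+|b_+|)^{-\dim W}(1+|gb|)^{-2}e^{-b_-^2},
\]
with $b_-=0$ in the second case.

The operator norm of $g$ on $W$ is $\|g\|$, and we may assume that it exceeds $1$. Let $a$ be a unit eigenvector of ${}^tgg\in O(W)$ with eigenvalue $\|g\|^2$. Then $|gb|\ge C^{-1}\|g\|\,|a\cdot b|$, where $a\cdot b$ is the dot product of coordinate vectors. As $a$ is isotropic, its component $a_+$ has length $2^{-1/2}$. Integrating first in the direction $a_+$ therefore gives $O(\|g\|^{-1})$, and the remaining integral converges.
\end{proof}

\begin{prop}\label{prop:heat}
Let $\beta$ be a measurable form on $Y$, of degree complementary to that of $\psi(\sigma_b)$. Assume that $M=\int_Y|\beta(z)|\,\|z\|^{-1}dz$ is finite. Then for every $f\in\cS(W)$,
\[
\int_Wf(b)\Big(\int_Y\beta\wedge\psi(\sigma_b)\Big)db=\int_W(\cK f)(b)\Big(\int_Y\beta\wedge\delta(\sigma_b)\Big)db .
\]
Both integrands on $W$ have $L^1$-norm at most $C_fM$.
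\end{prop}

\begin{proof}
By Lemma \ref{lem:heat} and Fubini's theorem, the left hand side equals
\[
\int_Y\beta(z)\wedge\langle\psi_z,f\rangle=\int_Y\beta(z)\wedge\langle\delta_z,\cK f\rangle .
\]
Consider the manifold of pairs $(b,z)$ with $b\ne0$ and $\sigma_b(z)=0$. Its projections to $Y$ and to $W$ are submersions. Pulling back the Dirac current of the zero section along $(b,z)\mapsto\sigma_b(z)$, and multiplying by $\beta$ and $(\cK f)(b)\,db$, gives a density on this manifold. Its total variation is at most $C_fM$ by Lemma \ref{lem:heat}. Integrating it first along the fibers over $Y$ gives the last display. Integrating it first along the fibers over $W$ gives the right hand side of the proposition.
\end{proof}

\subsection{Orbital integrals for tori}
Fix a separable $A$ and use the notation of \S\ref{ss:torus}. For $f\in\cS(B\times B)$, let $O(m,f,s)\,dm$ be the pushforward of $f\eps e^{-s\ell}\,db$ under $b\mapsto m$. Here $\eps$ and $\ell$ are evaluated at $(A,b,0)$. Up to a factor $Ce^{C's}$ with $C\neq0$, we have
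\[
O(m,f,s)=\int_{B^\times}f(m/t,t)\,\sgn\Nm(t)\,|\Nm(m/t^2)|^{s/2}\,d^\times t .
\]
For $m\in B^\times$ this is continuous in $f$ and entire in $s$. Similarly, for $f_c\in\cS(V_c)$, let $O(m,f_c)\,dm$ be the pushforward of $f_c\,du$ to $B_c$. By a \emph{product function} we mean a product of functions on the summands given by the field factors of $B$.

\begin{lem}\label{lem:torus}
Let $f\in C_c^\infty(B\times B)$ be a product function supported over $B_c$.

\smallskip\noindent
(1) Let $m\in B^\times$ differ in sign from $c$ in $j$ real coordinates. Then $O(m,\cK f,s)$ vanishes at $s=0$ to order at least $j$.

\smallskip\noindent
(2) There is $f_c\in C_c^\infty(V_c)$ such that, for all $m\in B_c$,
\[
O(m,f,0)=O(m,f_c)\qquad\text{and}\qquad O(m,\cK f,0)=O(m,\cK f_c).
\]
\end{lem}

\begin{proof}
By \eqref{eq:K}, it suffices to prove both statements with $\cU_\tau$ in place of $\cK$, for a function $f_c$ independent of $\tau$. The operator $\cU_\tau$ and the orbital integrals factor over the field factors of $B$. So we may assume that $B$ is a field. If $B=\C$, then $B\times B$ and $V_c$ are isomorphic as quadratic spaces, compatibly with $m$, and $\eps$ is constant. There is nothing to prove in this case.

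For $B=\R$ we use the compatibility of transfer and Fourier transform in rank one, cf. \cite{Z14,Xue}, whose short proof we recall. For $\alpha\alpha'\ne0$,
\[
\int_0^\infty\sin(\alpha t+\alpha'/t)\frac{dt}t=\begin{cases}\pi\sgn(\alpha)J_0(2\sqrt{\alpha\alpha'})&\text{if }\alpha\alpha'>0,\\0&\text{if }\alpha\alpha'<0.\end{cases}
\]
The integrals over subintervals are bounded uniformly in $\alpha$ and $\alpha'$, by comparison with $\int\sin(r)\,dr/r$. We may therefore interchange the Fourier integral and the orbital integral. Put
\[
(\mathcal H\varphi)(m)=4\pi\int_{mm'>0}\varphi(m')J_0(8\pi\sqrt{mm'})\,dm' .
\]
For arbitrary Schwartz functions $f$ and $f_c$, we obtain
\[
O(m,\cF^{\pm1}f,0)=\pm i\sgn(m)\,\mathcal H\big(O(\cdot,f,0)\big)(m),\qquad
O(m,\cF^{\pm1}f_c)=\mathcal H\big(O(\cdot,f_c)\big)(m).
\]
The second formula is the Fourier transform in polar coordinates. Since $Q=2m$, the operator $\cU_\tau$ acts on orbital integrals by $\mathcal He^{4\pi i\tau m}\mathcal H$ on both sides. This operator treats the two half-lines separately, which proves (1). For (2), take $f_c$ to be the radial function with $O(\cdot,f_c)=O(\cdot,f,0)$.
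\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}
We use induction on $n$, starting from Lemma \ref{lem:rank1}. Let $n\ge2$. The Taylor coefficients of $I(y,s)$ and the function $\Int(x)$ are continuous on the regular semi-simple locus. So we may assume that $A$ is separable.

Fix $A$ and $c$, and let $k$ be the index of the orbits with parameter in $B_c$. Write $y_m$ for the orbit with parameter $m$, and $x_m$ for its match. Let $f$ be any function as in Lemma \ref{lem:torus}.

\medskip\noindent
\emph{The order of vanishing.} We have $|\lambda(z)|\le n\log\|z\|$. By \eqref{eq:mu} and Lemma \ref{lem:integrable}, Proposition \ref{prop:heat} applies to $\beta=e^{s\lambda}\psi(\sigma_A)$, uniformly for $|s|\le1/2n$. Using \eqref{eq:I} and Proposition \ref{prop:period}, we obtain the recursion
\begin{equation}\label{eq:recursion}
\int_Wf(b)\,\eps(y)e^{-s\ell(y)}I(y,s)\,db=\int_{\tr m>0}O(m,\cK f,s)\,I(y_m^\flat,s)\,dm,
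\end{equation}
where $y=(A,b,0)$. Suppose that $m$ differs in sign from $c$ in $j$ coordinates. Then $k(m)\ge k-j$ by \eqref{eq:index}. The first factor on the right vanishes at $s=0$ to order at least $j$, by Lemma \ref{lem:torus}. The second vanishes to order at least $k(m)$, by \S\ref{ss:flat} and induction. So the integrand vanishes to order at least $k$.

The $L^1$-norm of the integrand is bounded on the circle $|s|=1/2n$. By Cauchy's formula and Fubini's theorem, the left hand side of \eqref{eq:recursion} vanishes to order at least $k$ as well. As $f$ is arbitrary, the same holds for $I(y,s)$ at every point over $B_c$.

To see that the bound is attained, take $A$ diagonal and $m$ with $k$ negative coordinates. Replace $A$ by $tA$ and let $t\to\infty$. This does not change $\eps$, $\ell$ or $m$. The integral in \eqref{eq:splitGL} tends to $0$, locally uniformly in $s$, by \eqref{eq:mu} and Lemma \ref{lem:integrable}. So the coefficient of $s^k$ in $I(y,s)$ tends to $\prod_{m_i<0}I_1'(m_i)>0$. This proves (1), and also (2) for $k\ge2$.

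\medskip\noindent
\emph{The first derivative.} Now let $k\le1$, and apply Proposition \ref{prop:heat} to the form $\beta_A$ on $X$. By \eqref{eq:splitGL} and Proposition \ref{prop:period},
\begin{equation}\label{eq:recGL}
\int_{B_c}O(m,f,0)\big(I'(y_m)-P'(m)\big)dm=\int_{m\in B_c,\ \tr m>0}O(m,\cK f,0)\,I'(y_m^\flat)\,dm .
\end{equation}
The other components of $B^\times$ do not contribute, by Lemma \ref{lem:torus} (1). The functions $O(\cdot,f,0)$ run through all products of test functions on the factors of $B_c$. So a continuous function on $B_c$ is determined by its integrals against them.

If $k=0$, the right hand side vanishes by induction, and $P'(m)=0$ by Lemma \ref{lem:rank1}. Hence $I'(y_m)=0$.

If $k=1$, then $V_c$ has signature $(n-1,1)$. Take $f_c$ from Lemma \ref{lem:torus} (2), and apply Proposition \ref{prop:heat} to the form $\beta_A$ on the ball of $V_c$. By \eqref{eq:splitU} and Proposition \ref{prop:period},
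\begin{equation}\label{eq:recU}
\int_{B_c}O(m,f_c)\big(\Int(x_m)-P'(m)\big)dm=\int_{m\in B_c,\ \tr m>0}O(m,\cK f_c)\,\Int(x_m^\flat)\,dm .
\end{equation}
By induction, $I'(y_m^\flat)=\Int(x_m^\flat)$. So the right hand sides of \eqref{eq:recGL} and \eqref{eq:recU} agree. Comparing the left hand sides gives $I'(y_m)=\Int(x_m)$. \qed

\section{Passage to Lie groups}\label{s:group}

Let $V$ have signature $(n-1,1)$, and put $U=U(V)$ and $U^\sharp=U(V^\sharp)$. The group $U$ acts diagonally on $D\times D^\sharp$, and $U^\sharp$ acts on the second factor.

\begin{defn}\label{def:green}
A \emph{Schwartz Green current} for $\Delta$ is a $U$-invariant locally integrable form $\cG$ of type $(n-1,n-1)$ on $D\times D^\sharp$, with the following properties. It is smooth off $\Delta$. The current $\Omega=dd^c\cG+\delta_\Delta$ is smooth. At distance at least $1$ from $\Delta$, the form $\cG$ and all its covariant derivatives are $O(e^{-N\dist(\cdot,\Delta)})$ for every $N$. For regular semi-simple $g\in U^\sharp$, we put
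\[
\Int_\cG(g)=\frac12\int_\Delta g^*\cG+\frac12\int_{D\times D^\sharp}g^*\Omega\wedge\cG .
\]
\end{defn}

The first integral converges because $g$ fixes no point of $D$ and because of \eqref{eq:proper}. The second is treated in \S\ref{ss:proof_group}. Examples of such currents are constructed in Proposition \ref{prop:admissible}.

We will use the following dictionary. Let $T_g$ be a $U$-equivariant family of top forms on $D$, indexed by $g\in U^\sharp$. Its \emph{coefficient} $f(g)$ is the value of $T_g$ at $o$, divided by the volume form induced by the Haar measure on $U$. Then $\int_DT_g=\Orb(g,f)$.

\subsection{Comparison of Green currents}\label{ss:comparison}
The method of this subsection is that of \cite[\S3]{Qiu}. We give the proofs because our currents are only $U$-invariant. The first step is an equivariant form of \cite[Theorem 1.2.2]{GiS}.

\begin{lem}\label{lem:regular}
Let $U$ act properly and holomorphically on a complex manifold $\cY$, and let $Z\subset\cY$ be closed and invariant. Let $T$ be an invariant current of pure type which is smooth off $Z$, and suppose that $\partial\dbar T$ is smooth. Then $T=\alpha+\partial\beta_1+\dbar\beta_2$, where $\alpha$ is a smooth invariant form and the $\beta_i$ are invariant currents smooth off $Z$.
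\end{lem}

\begin{proof}
Let $\mathcal Q$ be the double complex of invariant currents smooth off $Z$, modulo smooth invariant forms. Let $\square$ be the $\dbar$-Laplacian of an invariant hermitian metric. It is injective on $\mathcal Q$ by elliptic regularity.

We claim that it is also surjective. Choose a smooth function $\chi$ with $\int_Uh_*\chi\,dh=1$, whose support meets $U\cdot C$ in a compact set for every compact $C$. Given a representative $T_1$ of a class in $\mathcal Q$, a parametrix provides a current $S$ such that $\square S-\chi T_1$ is smooth. It is smooth off $Z\cap\supp\chi$. After multiplying by a cutoff function, we may assume that its support has the same property as that of $\chi$. The integral $\int_Uh_*S\,dh$ is then locally over a compact set of $h$, and it defines a preimage of $T_1$ in $\mathcal Q$.

It follows that $\mathcal Q$ is exact for $\dbar$, and by conjugation also for $\partial$. We now show, by induction on $q$, that a class $T\in\mathcal Q^{p,q}$ with $\partial\dbar T=0$ lies in $\operatorname{im}\partial+\operatorname{im}\dbar$. Write $\partial T=\dbar T'$, with $T'$ of type $(p+1,q-1)$. Then $\partial\dbar T'=0$. So $T'=\partial a+\dbar a'$ by induction, or trivially if $q=0$. Hence $T+\dbar a$ is $\partial$-closed, and therefore $\partial$-exact.
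\end{proof}

For $|\xi|=1$, let $c_\xi(g)=-i(g+\xi)(g-\xi)^{-1}$ be the Cayley transform. Where it is defined, it maps $S_{n+1}$ to $\gl_{n+1}(\R)$ and $U^\sharp$ to $\Herm(V^\sharp)$. It preserves regular semi-simplicity and matching.

A \emph{$\xi$-cutoff} is a smooth, compactly supported function $\theta$ of the characteristic polynomial, supported where this polynomial does not vanish at $\xi$. On the support of $\theta$, the quantities $|\det(g-\xi)|^{\pm1}$ and $Q(c_\xi g)$ are bounded. By Cramer's rule, $g$ and $c_\xi g$ are polynomially bounded in terms of each other there, and all derivatives of $c_\xi$ have polynomial growth.

\begin{prop}\label{prop:compare}
Let $\theta$ be a $\xi$-cutoff. There is a Schwartz function $f$ on $U^\sharp$ such that, for all regular semi-simple $g$,
\[
\theta(g)\Big(\int_\Delta g^*\cG-2\Int(c_\xi g)\Big)=\Orb(g,f).
\]
\end{prop}

\begin{proof}
Consider the complex manifold
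\[
\cY=\{(g,z)\in\GL(V^\sharp)\times D\mid gz\in D^\sharp,\ \det(g-\xi)\ne0\},
\]
on which $U$ acts properly. Let $Z$ be the locus $gz=z$. It is the inverse image of $\Delta$ under the submersion $p(g,z)=(z,gz)$. Formula \eqref{eq:section} makes sense for any endomorphism of $V^\sharp$, and $\sigma(g,z)=\sigma_{c_\xi g}(z)$ is a transversal holomorphic section with the same zero locus $Z$. So Lemma \ref{lem:regular} applies to $T=p^*\cG-\fg(\sigma)$.

Restrict to the slices $\{g\}\times D$ with $g\in U^\sharp$. There $T$ has top degree, so $T=\alpha+d(\beta_1+\beta_2)$ off $Z$. Let $\chi$ be a compactly supported smooth function of $\dist(z,gz)$ which equals $1$ near $0$. Then
\[
T'=T-d\big(\chi\cdot(\beta_1+\beta_2)\big)
\]
agrees with $\alpha$ near $Z$, and so extends to a smooth equivariant family of top forms on $D$. If $g$ is regular semi-simple, its slice misses $Z$, and $\chi(g,\cdot)$ has compact support by \eqref{eq:proper}. Hence $T$ and $T'$ have the same integral over this slice.

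Let $f$ be $\theta$ times the coefficient of $T'$. Outside a compact subset of $U^\sharp$, the coefficient of $T'$ is that of $p^*\cG-\fg(\sigma)$. The first term decreases rapidly with all derivatives by Definition \ref{def:green}. On the support of $\theta$, so does the second, by \eqref{eq:majorant} and the bounds for $c_\xi$. Thus $f$ is a Schwartz function.
\end{proof}

\subsection{Proof of Theorem \ref{thm:group}}\label{ss:proof_group}
Orbital integrals on $S_{n+1}$ are defined by \eqref{eq:orb}, with $\eps$ replaced by the transfer factor $\epsilon$ of \cite[\S5.1]{MSY}. By \cite[Lemma 5.3]{MSY} and its proof,
\[
\eps(c_\xi\gamma)=r_\xi(\gamma)\epsilon(\gamma),
\]
where $r_\xi$ is a smooth function of the characteristic polynomial. The powers of $\gamma$ and those of $c_\xi\gamma$ give two bases of $\C[\gamma]$. So $c_\xi$ multiplies $\Delta^+$ and $\Delta^-$ by the same factor, and $\ell(c_\xi\gamma)=\ell(\gamma)$.

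The monic polynomials of degree $n+1$ with all roots on the unit circle form a compact set. Choose finitely many $\xi_j$-cutoffs $\theta_j$ whose sum $\theta$ is $1$ near this set. As in \cite[\S5.2]{MSY}, put
\[
\phi(\gamma)=\sum_j\theta_j(\gamma)\,r_{\xi_j}(\gamma)\,e^{2\pi Q(c_{\xi_j}\gamma)}\,\Phi(c_{\xi_j}\gamma).
\]
This is a Schwartz function, and
\[
\Orb(\gamma,\phi,s)=\sum_j\theta_j(\gamma)\,I(c_{\xi_j}\gamma,s).
\]
In index $0$ we have $\theta(\gamma)=1$. So Theorem \ref{thm:main} gives part (1). In index $1$ it gives
\[
\partial\Orb(\gamma,\phi)=\sum_j\theta_j(g)\Int(c_{\xi_j}g).
\]
By Proposition \ref{prop:compare}, this differs from $\frac12\theta(g)\int_\Delta g^*\cG$ by the orbital integral of a Schwartz function. It remains to show that the other two pieces of $\Int_\cG(g)$ are such orbital integrals.

First, the coefficient of $g^*\cG|_\Delta$ is singular only on the stabilizer of $o$ in $U^\sharp$. This group is compact, so $\theta=1$ near it. Hence $(1-\theta(g))\int_\Delta g^*\cG$ is the orbital integral of a Schwartz function.

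Second, identify $U\backslash(U\times U^\sharp)$ with $U^\sharp$ by $(h,a)\mapsto h^{-1}a$. Let $\Omega_i$ and $\cG_i$ be the components of $\Omega$ and $\cG$ in dual frames, viewed as functions on this quotient. Then
\[
\int_{D\times D^\sharp}g^*\Omega\wedge\cG=\sum_i\int_U\int_{U^\sharp}\Omega_i(h^{-1}ga)\,\cG_i(h^{-1}a)\,da\,dh=\Orb(g,f_1),
\]
where $f_1(g)=\sum_i\int\Omega_i(ga)\cG_i(a)\,da$. The $\Omega_i$ are Schwartz functions, and the $\cG_i$ are integrable against every power of $\|a\|$. So $f_1$ is a Schwartz function and the integrals converge absolutely. \qed

\begin{rmk}\label{rmk:transfer}
Suppose that $f_\cG$, together with the zero function in all other signatures, has a transfer $f'$ to $S_{n+1}$. Let $a\in G$ be the scalar $\exp(1/n)$, and put $f''(\gamma)=f'(a\gamma a^{-1})-f'(\gamma)$. Then $\Orb(\gamma,f'',s)=(e^s-1)\Orb(\gamma,f',s)$. So $\phi-f''$ is a Gaussian test function whose derivative is exactly $\Int_\cG(g)$ in index $1$, and $0$ in every other index.
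\end{rmk}

\section{Archimedean heights}\label{s:global}

\subsection{Diagonal cycles}
Let $F/F_0$ be a CM extension with $F_0\ne\mathbb Q$. Let $\A_f$ be the ring of finite adeles of $F_0$, and let $v_0$ be a real place. Let $\mathbf V$ be a hermitian space of dimension $n$ over $F$, of signature $(n-1,1)$ at $v_0$ and $(n,0)$ at the other real places. Put $\mathbf U=U(\mathbf V)$, $\mathbf U^\sharp=U(\mathbf V\oplus Fe)$ and $\mathbf G=\mathbf U\times\mathbf U^\sharp$. We use a product of Haar measures on $\mathbf G(\A_f)$. For a neat compact open subgroup $K$,
\[
\mathrm{Sh}_K=\mathbf G(F_0)\backslash\big((D\times D^\sharp)\times\mathbf G(\A_f)/K\big)
\]
is a compact K\"ahler manifold of dimension $2n-1$.

Let $\varphi$ be a real valued, compactly supported function on $\mathbf U(\A_f)\backslash\mathbf G(\A_f)/K$. Let $T$ be a $U$-invariant current on $D\times D^\sharp$ which decreases rapidly away from $\Delta$. Its Poincar\'e series $T[\varphi]$ is the current on $\mathrm{Sh}_K$ whose pullback to $(D\times D^\sharp)\times\{a\}$ is
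\[
\sum_{r\in\mathbf U(F_0)\backslash\mathbf G(F_0)}\varphi(ra)\,r^*T .
\]
The sum converges absolutely, because the number of translates of $\Delta$ that occur within distance $R$ of a point grows at most exponentially in $R$. The current $\delta_\Delta[\varphi]$ is the current of a cycle $Z(\varphi)$ of codimension $n$. These cycles are the linear combinations of Hecke translates of the diagonal cycle.

A Green current $\fg_Z$ for a cycle $Z$ is \emph{admissible} if $dd^c\fg_Z+\delta_Z$ is harmonic and $\fg_Z$ has harmonic projection $0$. It is unique modulo $\operatorname{im}\partial+\operatorname{im}\dbar$, and we take it to be smooth off $Z$. For disjoint cycles of codimension $n$, put
\[
\langle Z_1,Z_2\rangle_{v_0}=\frac12\int_{Z_2}\fg_{Z_1}.
\]
For homologically trivial cycles this is, up to normalization, the local Beilinson--Bloch height.

\subsection{Admissible currents as Poincar\'e series}
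The next proof uses a multiplier with prescribed zeros, an idea taken from \cite{BLZZ}.

\begin{prop}\label{prop:admissible}
There is a Schwartz Green current $\cG_K$ such that $\cG_K[\varphi]$ is an admissible Green current for $Z(\varphi)$, for every $\varphi$ of level $K$.
\end{prop}

\begin{proof}
Let $\square$ be $1/2\pi$ times the $\dbar$-Laplacian. By the K\"ahler identities,
\begin{equation}\label{eq:kahler}
\square^2T=dd^c(dd^c)^*T
\end{equation}
for closed currents $T$ of type $(n,n)$. Let $t_1,t_2,\dots$ be the positive eigenvalues of $\square$ on $(n,n)$-forms on $\mathrm{Sh}_K$. By Weyl's law, $\sum t_j^{-p-1}<\infty$ for some integer $p\ge1$. The canonical product $\Pi(t)$ of genus $p$ with zeros $t_j$ satisfies $|\Pi(t)|\le\exp(C|t|^{p+1})$, and it is $1+O(t^2)$ at $0$. Consider the entire functions
\[
H(t)=\Pi(t)\exp(-t^{p+2}),\qquad H_1(t)=\frac{1-H(t)}{t^2}.
\]
On each horizontal strip, $H(z^2)$ decreases rapidly, and the $j$-th derivative of $H_1(z^2)$ is $O((1+|z|)^{-4-j})$. Shifting contours shows that the Fourier transforms of these two even functions are smooth away from $0$. It also shows that they decay, with all derivatives, faster than every exponential.

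Express $H(\square)$ and $H_1(\square)$ on $D\times D^\sharp$ through the wave operators $\cos(\tau\sqrt\square)$. By finite propagation speed \cite[\S1]{CGT}, each covariant derivative of their kernels at points of large distance $R$ is bounded by the integrals, over $|\tau|\ge R/C$, of finitely many derivatives of these Fourier transforms. So it is $O(e^{-NR})$ for every $N$. The operator $H(\square)$ is smoothing. Since $\square^2H_1(\square)=1-H(\square)$, the operator $H_1(\square)$ is locally pseudodifferential of order $-4$.

It follows that
\[
\cG_K=-(dd^c)^*H_1(\square)\,\delta_\Delta
\]
is invariant, smooth off $\Delta$, and rapidly decreasing away from $\Delta$. It is locally integrable, being an operator of order $-2$ applied to a measure. By \eqref{eq:kahler},
\[
dd^c\cG_K+\delta_\Delta=H(\square)\delta_\Delta,
\]
which is smooth. So $\cG_K$ is a Schwartz Green current.

The wave operators commute with Poincar\'e series, again by finite propagation speed. Hence
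\[
\cG_K[\varphi]=-(dd^c)^*H_1(\square)\,\delta_{Z(\varphi)},\qquad dd^c\cG_K[\varphi]+\delta_{Z(\varphi)}=H(\square)\,\delta_{Z(\varphi)}
\]
on $\mathrm{Sh}_K$. The first current is orthogonal to harmonic forms. The second is harmonic, because $H$ vanishes at every $t_j$.
\end{proof}

\subsection{The semi-global identity}
View two functions $\varphi_1,\varphi_2$ of level $K$ as functions on $\mathbf U^\sharp(\A_f)$, through $(h,a)\mapsto h^{-1}a$. Put
\[
f(g)=\int_{\mathbf U^\sharp(\A_f)}\varphi_1(ga)\varphi_2(a)\,da .
\]
We say that the pair has \emph{regular support} if there is a finite place at which all elements of $\supp(\varphi_1)\supp(\varphi_2)^{-1}$ are regular semi-simple. The cycles $Z(\varphi_1)$ and $Z(\varphi_2)$ are then disjoint.

Let $f'\in C_c^\infty(S_{n+1}(\A_f))$ be a transfer of $f$. This means that $\Orb(\gamma,f')=\Orb(g,f)$ if $\gamma$ matches $g\in\mathbf U^\sharp(\A_f)$, and that $\Orb(\gamma,f')=0$ if there is no such $g$. Transfers exist by \cite{Z14,Yun}. For each real place $v$, let $\phi_v$ be the function of Theorem \ref{thm:group}. For a Schwartz function $f_\infty$ on $U^\sharp$, define
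\begin{align*}
\partial J_{v_0}(f')&=\sum_\gamma\partial\Orb(\gamma,\phi_{v_0})\,\Orb(\gamma,f')\prod_{v\mid\infty,\ v\ne v_0}\Orb(\gamma,\phi_v,0),\\
J(f_\infty\otimes f)&=\sum_g\Orb(g,f_\infty)\,\Orb(g,f).
\end{align*}
The sums run over the regular semi-simple orbits in $S_{n+1}(F_0)$ and in $\mathbf U^\sharp(F_0)$. The second converges absolutely because $\mathbf U$ is anisotropic. The convergence of the first is part of the next statement.

\begin{thm}\label{thm:global}
Let $f_K$ be the function attached to $\cG_K$ by Theorem \ref{thm:group}. For every pair $\varphi_1,\varphi_2$ of level $K$ with regular support,
\[
\partial J_{v_0}(f')=\operatorname{vol}(K)\,\big\langle Z(\varphi_1),Z(\varphi_2)\big\rangle_{v_0}+J(f_K\otimes f).
\]
\end{thm}

\begin{proof}
Write $\cG=\cG_K$. By Proposition \ref{prop:admissible}, the form $\Omega[\varphi_1]$ is harmonic and $\cG[\varphi_2]$ has harmonic projection $0$. So
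\[
\big\langle Z(\varphi_1),Z(\varphi_2)\big\rangle_{v_0}=\frac12\int_{Z(\varphi_2)}\cG[\varphi_1]+\frac12\int_{\mathrm{Sh}_K}\Omega[\varphi_1]\wedge\cG[\varphi_2].
\]
We unfold the two Poincar\'e series, which converge absolutely. The orbits of $\mathbf G(F_0)$ on pairs of cosets correspond to the $\mathbf U(F_0)$-conjugacy classes of elements $g\in\mathbf U^\sharp(F_0)$. By the support condition, only regular semi-simple classes occur, and these have trivial stabilizer. The finite part of the term for $g$ is
\[
\int_{\mathbf U(\A_f)}\int_{\mathbf U^\sharp(\A_f)}\varphi_1(h^{-1}ga)\,\varphi_2(h^{-1}a)\,da\,dh=\Orb(g,f).
\]
We obtain the absolutely convergent expansion
\[
\operatorname{vol}(K)\,\big\langle Z(\varphi_1),Z(\varphi_2)\big\rangle_{v_0}=\sum_g\Int_\cG(g)\,\Orb(g,f).
\]

On the linear side, each $\gamma$ matches a unique orbit for a unique hermitian space over $F$. Suppose that the term for $\gamma$ in $\partial J_{v_0}(f')$ is non-zero. This hermitian space then agrees with $\mathbf V$ at the finite places, by the choice of $f'$. By Theorem \ref{thm:group} (1), it is positive definite at the real places $v\ne v_0$ and has signature $(n-1,1)$ at $v_0$. So it is $\mathbf V$, by the Hasse principle. Theorem \ref{thm:group} (2) now gives
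\[
\partial J_{v_0}(f')=\sum_g\big(\Int_\cG(g)+\Orb(g,f_K)\big)\Orb(g,f),
\]
which completes the proof.
\end{proof}

\end{document}
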